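\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pf}{\mathrm{f.p.}\!\int}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
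\numberwithin{equation}{section}

\title{Self-Sustained Waves near Couette Flow in the Boussinesq System\\ at Large Richardson Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stably stratified Couette flow for the 2D dissipative Boussinesq system in a periodic channel with Navier boundary conditions, at any fixed Prandtl number. For large Richardson number $R$ this flow is linearly stable at every viscosity $\nu$. We prove that it is nevertheless not globally stable. For almost every large $R$ and every small $\nu$, we construct an exact solution at distance $\nu^{1/2}$ from it which is time-periodic in a moving frame. The spatial period converges as $\nu\to0$, and the local Richardson number is $R+O(\nu^{1/2})$ at all points and times. Thus no Richardson number criterion guarantees a return to laminar flow. The solution consists of three internal waves which draw energy from the shear through the critical layers of their beats.
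\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the Boussinesq system in the channel $\T_L\times[0,1]$, where $\T_L=\R/L\mathbb Z$:
\[
\partial_t v+v\cdot\nabla v+\nabla p=\nu\Delta v-\rho\mathfrak g(0,1),\qquad \partial_t\rho+v\cdot\nabla\rho=\kappa\Delta\rho,\qquad \nabla\cdot v=0 .
\]
On the walls we prescribe $v^2=0$, $\partial_yv^1=1$ and $\rho=1-\mathfrak by$, with $\mathfrak b>0$. The laminar solution is the \emph{stably stratified Couette flow} $v=(y,0)$, $\rho=1-\mathfrak by$. Its Richardson number is $R=\mathfrak{bg}$. Put
\[
N=\sqrt R,\qquad \mu=\sqrt{R-1/4},\qquad P=\kappa/\nu .
\]
Write $v=(y,0)+u$ with $u=\nabla^\perp\psi=(-\psi_y,\psi_x)$, and $\rho=1-\mathfrak by-\mathfrak b\theta/N$. With $D_t=\partial_t+y\partial_x$ and $\{f,g\}=f_xg_y-f_yg_x$, perturbations with zero net flux satisfy
\begin{equation}\label{eq}
\begin{cases}
D_t\omega+\{\psi,\omega\}=\nu\Delta\omega+N\theta_x,\\
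D_t\theta+\{\psi,\theta\}=\kappa\Delta\theta-N\psi_x,\\
\Delta\psi=\omega,\qquad \psi=\omega=\theta=0\ \text{ at }y=0,1 .
\end{cases}
\end{equation}
The conditions on the velocity are the Navier conditions used in \cite{BHIW}.

The \emph{stability threshold} problem asks for the least $\gamma$ such that perturbations of size $\ll\nu^\gamma$ stay small and decay. Under the Miles--Howard condition $R>1/4$ \cite{Howard,Miles}, with comparable $\nu$ and $\kappa$, Zhai and Zhao \cite{ZZ} proved $\gamma\le1/2$ on $\T\times\R$. Knobel \cite{Knobel} and Ren and Wei \cite{RW} improved this to $1/3$. Arbon \cite{Arbon}, whose paper is our starting point, obtained stability for $\gamma>1/2$ on $\R^2$ in norms of low regularity. Without dissipation, the vorticity grows for a long time \cite{BBCD}. None of these results says whether any perturbation of the dissipative flow fails to decay.

This is the question of \emph{subcritical transition}. Since Richardson \cite{Richardson} it has been asked whether strong enough stratification rules out sustained motion. See \cite{AHMR} for an energy--Casimir argument suggesting the value $R=1$, and \cite{GSA} for evidence against any critical value. In numerical work on a two-dimensional mixing layer with $\nu=\kappa$, Parker, Caulfield and Kerswell \cite{PCK} found nonlinear steady states only slightly above $1/4$. Three-dimensional states of stratified Couette flow were computed in \cite{LEK,OK}. Other profiles can be linearly destabilized by viscosity when $R>1/4$ \cite{ML}.

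The mechanisms closest to ours come from the formal theory of \emph{wave interactions}. Resonant and explosive triads in stratified shear flows are studied in \cite{BG,Craik,Tsutahara}. The absorption of the beat of two waves is known in plasma physics as nonlinear Landau damping \cite{SG}. We combine such an absorption with a $1{:}2$ resonance.

We show that subcritical transition occurs at arbitrarily large Richardson numbers.

\begin{theorem}\label{main}
Fix $P>0$ and let $\kappa=P\nu$. There is $R_0=R_0(P)>1/4$ with the following properties.
\begin{enumerate}
\item[(i)] For every $R\ge R_0$, $\nu>0$ and $L>0$, the linearization of \eqref{eq} at zero is exponentially stable.
\item[(ii)] For almost every $R\ge R_0$ there are $L_*,\nu_0,C>0$ such that the following holds. For every $\nu\in(0,\nu_0)$ there are a period $L$ with $|L-L_*|\le C\nu^{1/2}$ and a smooth solution of \eqref{eq} which is time-periodic in a uniformly moving frame and satisfies, for all $t\in\R$,
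\[
\|u^2(t)\|_{L^2}\ge C^{-1}\nu^{1/2},\qquad \|(u,\theta)(t)\|_{H^{3/2}}+\|(u,\theta)(t)\|_{W^{1,\infty}}\le C\nu^{1/2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Along these solutions the local Richardson number $N(N+\theta_y)/(1+\partial_yu^1)^2$ is $R+O(\nu^{1/2})$ everywhere. For a homogeneous fluid with the same walls, the enstrophy identity shows that every perturbation decays. Stable stratification therefore destroys global stability.
\end{remark}

\begin{remark}
For these $R$, any threshold theorem for \eqref{eq} in $W^{1,\infty}$ or $H^s$, $s\le3/2$, which is locally uniform in $L$ must have $\gamma\ge1/2$. We do not prove a matching stability theorem, and we make no claim about the stability of the new solutions. The walls are essential to the construction, which does not treat $\R^2$ or no-slip conditions.
\end{remark}

Section \ref{outline} reduces Theorem \ref{main} to three statements, which are proved in Sections \ref{linear}, \ref{waves} and \ref{nonlinear}. The Appendix treats the critical layer.

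\section{Outline}\label{outline}

\subsection{Variables and Trapped Waves}

For $w=(\omega,\theta)$, write \eqref{eq} as $\LL_\nu w+B(w,w)=0$, where
\[
\LL_\nu w=(D_t\omega-N\theta_x-\nu\Delta\omega,\ D_t\theta+N\psi_x-\kappa\Delta\theta),\qquad B(w,w')=\{\psi,w'\}.
\]
On functions $w(y)e^{i(kx-\sigma t)}$ we have $\nabla=(ik,\partial_y)$, and we denote the resulting operator by $\LL_\nu(k,\sigma)$. Let $\|\cdot\|$ be the norm of $L^2(0,1)$ and let $\Lambda=(-\Delta)^{1/2}$ with Dirichlet conditions. We set
\[
\|w\|_j=\|\Lambda^{j-1}\omega\|+\|\Lambda^j\theta\|,\qquad j=0,1,2 .
\]
This is comparable to the $H^j$ norm of $(u,\theta)$. For $k\ne0$ put $c=\sigma/k$, $s=y-c$ and $\varepsilon=\nu/k$. The equation $\LL_\nu w=f=ik(F,G)$ reads
\begin{equation}\label{res}
s\omega+i\varepsilon\Delta\omega-N\theta=F,\qquad s\theta+i\varepsilon P\Delta\theta+N\psi=G,\qquad \Delta\psi=\omega .
\end{equation}
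It implies
\begin{equation}\label{TG}
\TT\psi:=\Delta\psi+\frac{N^2}{s^2}\psi=\frac{F-i\varepsilon\Delta\omega}{s}+\frac{N(G-i\varepsilon P\Delta\theta)}{s^2}.
\end{equation}

For $c<0$, let $E_m(c)$ be the $m$-th Dirichlet eigenvalue of $-\Delta\phi=E\phi/s^2$. It increases from $1/4$ to $\infty$ as $c$ goes from $0$ to $-\infty$. So $E_m(c)=N^2$ has a unique root $c=C_m(k)$, which is analytic in $(k,R)$. These are the classical \emph{trapped waves}; see \cite{CZN}. Reflection gives a second family with speeds $1-C_m(k)$. We write
\[
\Sigma(k)=\{0,k\}\cup\{kC_m(k),\ k-kC_m(k):m\ge1\}.
\]
A trapped wave with $c<0$ has the form $\psi=s\zeta$, $e=(\omega,\theta)=(-N^2\zeta/s,-N\zeta)$, where $\zeta$ is real and vanishes at the walls. The operator $\LL_0$ is skew for the form
\[
[w,w']=\int_0^1(\omega\bar\theta'+\theta\bar\omega')\,dy,\qquad w'=(\omega',\theta').
\]
Since $N\theta=s\omega$ for such a wave,
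\begin{equation}\label{pd}
\fp:=[e,e]>0,\qquad \fd:=(1+P)\int\nabla\omega\cdot\overline{\nabla\theta}=\frac{1+P}{N}\int s|\nabla\omega|^2>0 .
\end{equation}

\subsection{Outline of the Linearized Problem}

Throughout, $\ell=\log(1/\nu)$.

\begin{proposition}\label{resolvent}
If $N\ge N_0(P)$, then $\LL_\nu(k,\sigma)$ is invertible for all $k\neq0$, $\sigma\in\R$ and $\nu>0$. Suppose moreover that $|k|\ge k_0>0$, $\nu\le1/2$ and $\LL_\nu w=f$, and let $d=\dist(\sigma,\Sigma(k))$. Then, with constants depending on $N,P,k_0$,
\begin{align*}
\|w\|_0&\lesssim\ell^3\Big(\nu^{-1/3}+\min\Big\{\frac1d,\frac1{\nu k^2}\Big\}\Big)\|f\|_0,\\
\|w\|_1&\lesssim\ell^3\Big(\nu^{-2/3}+\min\Big\{\frac{|k/\nu|^{1/3}}{d},\frac1{\nu|k|}\Big\}\Big)\|f\|_0,\\
\nu\|w\|_2&\lesssim\nu^{1/2}\|w\|_1+\|f\|_0 .
\end{align*}
\end{proposition}

We also need to measure absorption at a critical layer. Let $k>0$, $c\in(0,1)$ and $f=ik(F,G)$, where $F,G$ are real, analytic on $[0,1]$, and zero at the walls. Let $\phi_\pm$ be real solutions of $\TT\phi=0$ on $\{\pm s>0\}$ which vanish at the wall. Normalize them by $|s|^{-1/2}\phi_\pm=\sin(\mu\log|s|+\vartheta_\pm)+o(1)$ as $s\to0$, and define
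\begin{equation}\label{Ipm}
I_\pm=\pf_{\pm s>0}\Big(F+\frac{NG}{s}\Big)\frac{\phi_\pm}{s}\,dy .
\end{equation}
Here f.p.\ is Hadamard's finite part. Only powers $|s|^{j+1/2\pm i\mu}$ with $j\in\mathbb Z$ occur, so integration by parts produces no boundary term at $s=0$.

\begin{lemma}\label{layer}
Let $e^{\pi\mu}\ge3$. There are a real number $\fa$, continuous in $(R,k,c,f)$, and smooth functions $w^\nu$ vanishing at the walls, such that the following hold as $\nu\to0$, locally uniformly in the data.
\begin{enumerate}
\item[(a)] $\LL_\nu w^\nu=f+O(\nu)$ in $C^\infty$, $\|w^\nu\|_0\lesssim\ell^{1/2}$, and $\|w^\nu\|_j\lesssim\nu^{-j/3}$ for $j=1,2$.
\item[(b)] The measures $(\nu+\kappa)\re(\nabla\omega^\nu\cdot\overline{\nabla\theta^\nu})\,dy$ converge weakly to a point mass of size $k\fa$ at $y=c$.
\item[(c)] If $|I_\pm|>2|I_\mp|$, then $\pm\fa>0$.
\end{enumerate}
\end{lemma}

\subsection{Outline of the Nonlinear Problem}

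Take three trapped waves $e_j=(\omega_j,\theta_j)$ with displacements $\zeta_j$, phases $\varphi_j=k_jx-\sigma_jt$, wavenumbers $k_j>0$ and speeds $c_j<0$. For $j=1,2$, the \emph{beat} of waves $j$ and $3$ has phase $\varphi_j-\varphi_3$. It is forced by
\begin{equation}\label{beat}
f_je^{i(\varphi_j-\varphi_3)}=-B(e_je^{i\varphi_j},e_3e^{-i\varphi_3})-B(e_3e^{-i\varphi_3},e_je^{i\varphi_j}).
\end{equation}
When its speed lies in $(0,1)$, let $\fa_j$ be the number given by Lemma \ref{layer}. For $n=(p,l)\in\mathbb Z^2$ put
\[
k(n)=pk_1+lk_3,\qquad \sigma(n)=p\sigma_1+l\sigma_3,\qquad d(n)=\dist\big(\sigma(n),\Sigma(k(n))\big).
\]
Let $\PP=\pm\{(1,0),(2,0),(0,1)\}$ be the set of \emph{primary} harmonics, and fix $\eta=10^{-3}$.

\begin{definition}
The three waves are \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $(k_2,\sigma_2)=2(k_1,\sigma_1)$, $q=k_3/k_1\in\mathbb Q\cap(0,1)$, and $c_3\neq c_1$. Along the dispersion curves, $\sigma_2(2k)-2\sigma_1(k)$ has a simple zero at $k=k_1$. Also $\int\zeta_1^2\zeta_2/(y-c_1)\,dy\ne0$.
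\item[(A2)] Both beats have speed in $(0,1)$, and $\fa_1>0>\fa_2$.
\item[(A3)] $d(n)\gtrsim|n|^{-1-\eta}$ for all $n\notin\PP$ with $k(n)\ne0$.
\item[(A4)] There is $d_0>0$ such that $\max\{d(n),d(n+n')\}>d_0$ whenever $n'\in\PP$ and $|k(n)|$ is large.
\end{enumerate}
\end{definition}

Informally, (A2) says that the beats move wave action from wave $1$ to wave $3$, and from wave $3$ to wave $2$. The resonance (A1) then turns each unit of action of wave $2$ into two units of wave $1$. This gain pays for viscous losses. Conditions (A3) and (A4) control small divisors.

\begin{proposition}\label{exist}
Admissible waves exist for almost every sufficiently large $R$.
\end{proposition}

\begin{theorem}\label{construct}
If $N\ge N_0(P)$ and admissible waves exist, then the conclusion of Theorem \ref{main}(ii) holds for $R=N^2$.
\end{theorem}

\subsection{Proof of Main Theorem}

Part (ii) follows from Proposition \ref{exist} and Theorem \ref{construct}. For (i), the mode $k=0$ solves heat equations, and the energy identity gives uniform exponential decay when $\nu(1+k^2)$ is large. For fixed $k\ne0$ the generator is a bounded perturbation of $\operatorname{diag}(\nu\Delta,\kappa\Delta)$. Its eigenvalues in the closed right half-plane therefore stay bounded and vary continuously while $\nu$ ranges over a compact subset of $(0,\infty)$. There are none for large $\nu$, and by Proposition \ref{resolvent} none crosses the imaginary axis. \qed

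\section{Linear Estimates}\label{linear}

We may assume $k>0$. Set
\begin{gather*}
\delta=\varepsilon^{1/3},\qquad \rho=(s^2+\delta^2)^{1/2},\qquad \rho_0=\min_{[0,1]}\rho,\qquad Y=\|f\|_0/k,\qquad X=\|\theta\|+\|\nabla\psi\|+\|\psi/\rho\|,\\
\D^2=\varepsilon\int\Big(\frac{|\omega|^2+|\nabla\theta|^2}{\rho}+\frac{|\theta|^2+|\nabla\psi|^2}{\rho^3}+\frac{|\psi|^2}{\rho^5}\Big)dy .
\end{gather*}
The density will not appear again, so $\rho$ always denotes this weight.

\subsection{Dissipation of Wave Action}

\begin{lemma}\label{action}
If $N\ge N_0(P)$, every solution of \eqref{res} with $c\in\R$ satisfies $\D^2\lesssim Y^2/\delta^2+XY/\rho_0$.
\end{lemma}

\begin{proof}
Measure lengths in units of $N^{-1/3}\delta$, keeping $u$ and $\theta$ unchanged. With rescaled $F$ and $G$, the system becomes
\begin{equation}\label{resc}
a\omega+i\Delta\omega-\theta=F,\qquad a\theta+iP\Delta\theta+\psi=G,\qquad\Delta\psi=\omega,
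\end{equation}
where $a=s/(N^{2/3}\delta)$ has slope $a'=1/N$. In these variables our constants depend only on $P$. Let $r=(1+a^2)^{1/2}$, $Y_*=\|\Lambda^{-1}F\|+\|G\|$, and
\begin{gather*}
A=\|r^{-1/2}\omega\|+\|r^{-1/2}\nabla\theta\|,\qquad U=\|r^{-3/2}\nabla\omega\|,\\
B_1=\|r^{-3/2}\theta\|,\qquad B_2=\|r^{-3/2}\nabla\psi\|,\qquad B_3=\|r^{-5/2}\psi\| .
\end{gather*}
Test the first equation with $r^{-3}\omega$ and take the imaginary part. Then test the first equation with $r^{-3}\theta$, the third with $r^{-3}\psi$, and the second with $r^{-5}\psi$. This gives
\begin{align*}
U^2&\lesssim A(U+B_1)+Y_*(U+A),& B_1^2&\lesssim AB_1+(U+Y_*)(A+B_1),\\
B_2^2&\lesssim(A+B_2)B_3,& B_3^2&\lesssim(B_1+Y_*)B_3+A(B_2+B_3).
\end{align*}
The first line yields $U\lesssim A+Y_*+(AB_1)^{1/2}$, and then $B_1\lesssim A+Y_*$. The second line then yields $B_2+B_3\lesssim A+Y_*$.

Let $m$ be a smooth positive function of $a$, equal to $1/|a|$ for $|a|\ge1$. Test the first two equations with $m\psi$ and $m\theta$, and subtract the imaginary parts. The coupling terms cancel:
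\[
\re\int\omega\,\Delta(m\bar\psi)+P\re\int\nabla\theta\cdot\overline{\nabla(m\theta)}=\int(am)'\im(\psi'\bar\psi)+\im\int m(F\bar\psi-G\bar\theta).
\]
We have $|m^{(j)}|\lesssim N^{-j}r^{-1-j}$, and $(am)'=O(1/N)$ is supported in $|a|\le1$. Hence
\[
A^2\lesssim N^{-1}(A+Y_*)^2+Y_*\big(\|\theta/r\|+\|\nabla\psi/r\|+\|\psi/r^2\|\big).
\]
For large $N$ we absorb $N^{-1}A^2$. The resulting bound holds for the $B_j^2$ as well. Undoing the scaling, with constants now allowed to depend on $N$, proves the lemma.
\end{proof}

In particular $\LL_\nu(k,\sigma)$ is injective. It is Fredholm of index zero, so it is invertible.

\subsection{The Energy Norm}

Test the second equation of \eqref{res} with $s\theta/\rho^2$, and use $1\lesssim s^2/\rho^2+\delta^3/\rho^3$. This gives $\|\theta\|\lesssim\|\psi/\rho\|+\D+Y/\delta$. Test the first equation with $s\psi/\rho^2$, and use $\|\nabla\psi\|^2=-\int\rho^{-2}(s^2+\delta^2)\omega\bar\psi$. This gives
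\[
\|\nabla\psi\|^2\lesssim(\|\theta\|+\D)\|\psi/\rho\|+\D^2+XY/\delta .
\]
By Lemma \ref{action} and Young's inequality,
\begin{equation}\label{X}
X\lesssim\|\psi/\rho\|+Y/\delta .
\end{equation}

We estimate $\psi/\rho$ by duality. Let $\phi\in H^2\cap H^1_0$ be supported in $|s|\ge\delta$. Then $\|\rho\Delta\phi\|+\|\nabla\phi\|\lesssim\|\rho\TT\phi\|+\|\phi/\rho\|$. Multiply \eqref{TG} by $\phi$. After integration by parts, the viscous terms are multiples of $\varepsilon\int\omega\Delta(\phi/s)$ and of $\varepsilon\int\nabla\theta\cdot\overline{\nabla(\bar\phi/s^2)}$. We obtain
\begin{equation}\label{dual}
\Big|\int\psi\,\TT\phi\Big|\lesssim\Big(\frac Y{\rho_0}+\Big(\frac\delta{\rho_0}\Big)^{3/2}\D\Big)\big(\|\rho\TT\phi\|+\|\phi/\rho\|\big).
\end{equation}

\emph{A bound for all $c$.} On each component of $\{|s|>\rho_0\}$ we solve $\TT\phi=\bar\psi/s^2$ with $\phi=0$ at the wall. With $t=\log|s|$ and $\phi=|s|^{1/2}g(t)$, the equation is
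\[
g''+(\mu^2-k^2e^{2t})g=h,\qquad\|h\|_{L^2(dt)}\lesssim\|\psi/\rho\| .
\]
Where $ke^t\ge2N$, solve the coercive Dirichlet problem. This bounds $\|g\|_{H^1}$, and $g'$ at the left endpoint, by $C\|h\|$. If that region is empty, take zero Cauchy data at the wall. Now continue $g$ to the left as a solution of the initial value problem. The remaining interval has length $O(\ell)$, and $\int k^2e^{2t}dt\le2N^2$ on it. So $|g|+|g'|\lesssim\ell^{1/2}\|h\|$ there, and
\[
\|\phi/\rho\|+\|\phi'\|\lesssim\ell\|\psi/\rho\| .
\]
Cut $\phi$ off smoothly in $\rho_0\le|s|\le2\rho_0$ and apply \eqref{dual}. The commutator and the omitted region are controlled by $\|\psi/\rho\|_{L^2(|s|\le2\rho_0)}\lesssim(\rho_0/\delta)^{3/2}\D$. Thus $\|\psi/\rho\|\lesssim\ell(Y/\rho_0+(\rho_0/\delta)^{3/2}\D)$. With \eqref{X} and Lemma \ref{action},
\begin{equation}\label{general}
X\lesssim\ell^2\rho_0^2Y/\delta^3=\ell^2\rho_0^2\nu^{-1}\|f\|_0 .
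\end{equation}

\emph{A bound away from resonance.} Suppose $\dist(c,[0,1])\ge\delta$. By reflection we may take $c\le-\delta$. Let $S=1+\max_m|E_m(c)-N^2|^{-1}$. By the spectral theorem, the Dirichlet problem $\TT\phi=\bar\psi/s^2$ has a solution with $\|\phi/s\|\le S\|\psi/s\|$. Then \eqref{X}, \eqref{dual} and Lemma \ref{action} give
\[
X\lesssim\big(S+S^2\delta^3/\rho_0^3\big)Y/\rho_0+Y/\delta .
\]
Use this if $S\le\rho_0^3/\delta^3$, and \eqref{general} otherwise. In both cases
\begin{equation}\label{nonres}
X\lesssim\ell^2(SY/\rho_0+Y/\delta).
\end{equation}
Since $E_1\ge k^2c^2$, we have $S\lesssim1$ if $k|c|\ge2N$. We claim that in general
\begin{equation}\label{S}
S\lesssim\ell(1+k\rho_0/d).
\end{equation}
Let $s^{1/2}g(t)$ be an eigenfunction with $|E_m-N^2|\le1$ and $|c|\ge\delta/2$. The region $ks\le6N$ has $t$-length $O(\ell)$ and contains the part of the channel where $s\le e|c|$. It carries at least half of $\int g^2dt$, because $\int k^2s^2g^2dt\le E_m\int g^2dt$. By Gr\"onwall's inequality, $|g|+|g'|$ is comparable to a constant there. Therefore
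\[
|c|\frac{\partial E_m}{\partial|c|}=2E_m\frac{\int(|c|/s)g^2dt}{\int g^2dt}\gtrsim\frac1\ell .
\]
If $S\gg\ell$, a relative change of $c$ of size $O(\ell/S)$ thus reaches a root of $E_m=N^2$. Hence $d\lesssim k|c|\ell/S$, which proves \eqref{S}.

In summary, $X\lesssim\ell^2\|f\|_0/(k\delta)$ unless $\delta<\dist(c,[0,1])<2N/k$. In that range
\begin{equation}\label{sum}
X\lesssim\ell^3\min\Big\{\frac1{k\delta}+\frac1d,\ \frac{\rho_0^2}{\nu}\Big\}\|f\|_0 .
\end{equation}

\subsection{Higher Norms}

Test the first two equations of \eqref{res} with $\omega$ and $-\Delta\theta$, and add. The real and imaginary parts give
\begin{equation}\label{H1}
\dist(c,[0,1])\|w\|_1^2+\varepsilon\|w\|_2^2\lesssim\|w\|_0\|w\|_1+Y^2/\varepsilon .
\end{equation}
Since $k\|w\|_0\le\|w\|_1$, this implies the third estimate of Proposition \ref{resolvent}. Together with $\|w\|_1^2\le\|w\|_0\|w\|_2$, it also gives $\|w\|_1\lesssim\|w\|_0/\rho_0+Y/\delta^2$. Finally, $k\delta\gtrsim\nu^{1/3}$ and $k\delta^2\gtrsim\nu^{2/3}$, while $\delta\le\rho_0\lesssim1/k$ in the range of \eqref{sum}. The first two estimates follow, and Proposition \ref{resolvent} is proved. \qed

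\subsection{Estimates near a Trapped Wave}

\begin{lemma}\label{border}
Let $e_j$ be a trapped wave, continued smoothly in $k$. Let $(k,\sigma)$ be close to $(k_j,\sigma_j)$ and let $\nu\ge0$ be small. Then
\[
\LL_\nu w=f+h(\theta_j,0),\qquad[w,e_j]=0
\]
has a unique solution $(w,h)$ with $h\in\mathbb C$, and $|h|+\|w\|_0+\nu^{1/2}\|w\|_1+\nu\|w\|_2\lesssim\|f\|_0$.
\end{lemma}

\begin{proof}
Write $\LL_\nu=M_\nu+K$, where $M_\nu=iks-\operatorname{diag}(\nu,\kappa)\Delta$ and $K$ is compact on $H^{-1}\times L^2$. Since $|s|\gtrsim1$, energy estimates bound $M_\nu^{-1}$ uniformly on $L^2$ and $H^1_0$, and by duality on $H^{-1}$. It converges strongly to $M_0^{-1}$, so $M_\nu^{-1}K\to M_0^{-1}K$ in norm. It therefore suffices to solve the problem at $\nu=0$, $(k,\sigma)=(k_j,\sigma_j)$. There $\LL_0$ has index zero, kernel $\mathbb Ce_j$, and range $\{f:[f,e_j]=0\}$. Both $[e_j,e_j]$ and $[(\theta_j,0),e_j]$ are nonzero, so the problem is uniquely solvable. The higher norms follow from the energy identity and \eqref{H1}.
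\end{proof}

\section{Selection of the Waves}\label{waves}

Here we prove Proposition \ref{exist}. We use waves of high order $M$, which concentrate near $y=0$.

\subsection{The Resonant Pair}

For $c<0$ put $t=\log((1-c)/s)\in[0,T]$, where $T=\log(1-1/c)$. Define
\[
Q=\frac{k^2(1-c)^2(1-e^{-2T})}{4\mu},\qquad V(t)=\frac{4e^{-2t}}{1-e^{-2T}},\qquad\text{so that }\int_0^TV=2 .
\]
For $\psi=s^{1/2}g(t)$, the equation $\TT\psi=0$ is $g''+(\mu^2-\mu QV)g=0$. The Pr\"ufer angle, defined by $\tan\beta=\mu g/g'$, solves $\beta'=\mu-QV\sin^2\beta$ with $\beta(0)=0$. Write $\beta(T)=\mu T-\Theta(T,Q)$. Then $c=C_m(k)$ exactly when $\mu T-\Theta(T,Q)=m\pi$.

Let $Q\le8$ and $\epsilon=V(0)/\mu\lesssim\mu^{-1}+(\mu T)^{-1}$. Integration by parts gives $\int_t^TVe^{2i\beta}=O(\epsilon)$. Hence, for small $\epsilon$,
\begin{equation}\label{Theta}
\partial_Q\Theta=\int_0^TV\sin^2\beta\,\exp\Big(-Q\int_t^TV\sin2\beta\Big)dt=1+O(\epsilon),\qquad\partial_T\Theta=O(\mu\epsilon).
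\end{equation}
Doubling $k$ multiplies $Q$ by $4$. So $C_M(k)=C_{M-1}(2k)$ is equivalent to
\[
\mu T-\Theta(T,Q)=M\pi,\qquad\mu T-\Theta(T,4Q)=(M-1)\pi .
\]
Use the variables $(\mu T-M\pi,Q)\in[0,2]^2$. By \eqref{Theta}, for all $\mu\ge\mu_0$ and $M\ge M_0$, this is a $C^1$-small perturbation of an invertible linear system with solution $(\pi/3,\pi/3)$. It has a unique solution, which is nondegenerate and analytic in $\mu\in[\mu_0,\infty)$. This defines $k_1$ and waves $1$ and $2$. Nondegeneracy is the simple-zero condition in (A1).

Wave $3$ will have wavenumber $qk_1$ and order $M_3=M-M'$, with $M'\ge1$ independent of $M$.

\subsection{The Interaction Coefficients}

Let $s_j=y-c_j$. Let $k_b=k_j-k_3$ and $s_b$ refer to the beat, so that
\[
k_b(s_3-s_b)=k_j(s_3-s_j),\qquad k_b(s_j-s_b)=k_3(s_3-s_j).
\]
The forcing \eqref{beat} is $ik_b(F,G)$, where
\[
-k_b(F,G)=k_j(\psi_je_3'-\psi_3'e_j)+k_3(\psi_j'e_3-\psi_3e_j').
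\]
Substitute $\psi=s\zeta$ and $e=(-N^2\zeta/s,-N\zeta)$. With $H=1/s_j+1/s_3+1/s_b$, we find
\begin{equation}\label{FG}
F+\frac{NG}{s_b}=-N^2\Big\{H\big[(s_3-s_b)\zeta_j\zeta_3'+(s_j-s_b)\zeta_j'\zeta_3\big]-s_bH'\zeta_j\zeta_3\Big\}.
\end{equation}
This identity holds for any two trapped waves with $k_b\neq0$, whatever the signs of their wavenumbers. For equal speeds its right side is $-3N^2\zeta_j\zeta_3/s_j$.

Now let $M\to\infty$ with $\mu$ and $M'$ fixed, and with $q$ in a compact subset of $(0,1)$. Then $c_1\to0$ exponentially, $\Theta(T,\cdot)\to\Theta(\infty,\cdot)$, and $Q$ has a limit $Q_*$. Moreover
\begin{equation}\label{lambda}
\frac{c_3}{c_1}\to\lambda=\exp\frac{M'\pi+\Theta(\infty,Q_*)-\Theta(\infty,q^2Q_*)}{\mu}.
\end{equation}
Measure $y$ in units of $|c_1|$. For $j=1,2$, in the limit,
\[
s_j=y+1,\qquad s_3=y+\lambda,\qquad s_b=y-b,\qquad 1+b=\frac{q(\lambda-1)}{j-q}.
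\]
We will arrange $b>0$. Up to normalization, the profiles converge to
\[
\zeta_1=\zeta_2=s_1^{-1/2}\sin(\mu\log s_1),\qquad\zeta_3=(s_3/\lambda)^{-1/2}\sin(\mu\log(s_3/\lambda)).
\]
Up to signs and a common factor, $\zeta_b=\phi_\pm/s_b$ converges to
\[
s_b^{-1/2}\sin(\mu\log s_b+\vartheta)\quad(y>b),\qquad|s_b|^{-1/2}\sin(\mu\log(b/|s_b|))\quad(y<b).
\]
The Pr\"ufer angle of $\phi_+$ gives $\vartheta=\Theta(\infty,(j-q)^2Q_*)-\Theta(\infty,j^2Q_*)$, which is $O(q)$ by \eqref{Theta}.

The bounds $|\zeta|+|s\zeta'|\lesssim|s|^{-1/2}$ are uniform in $M$, so the integrand in \eqref{Ipm} is $O(y^{-5/2})$ for large $y$. Near $y=b$ the Frobenius series converge uniformly. Consequently $I_\pm$, up to signs and a common factor, converge to
\[
\Gamma_\pm=\pf_{\pm s_b>0}\Big\{H\big[(\lambda+b)\zeta_1\zeta_3'+(1+b)\zeta_1'\zeta_3\big]-s_bH'\zeta_1\zeta_3\Big\}\zeta_b\,dy ,
\]
where $y$ ranges over $(0,\infty)$. In the same way $\int\zeta_1^2\zeta_2/s_1\to\int_0^\infty e^{-3t/2}\sin^3(\mu t)\,dt>0$. This gives the last condition in (A1) for large $M$.

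\begin{lemma}\label{Gamma}
Let $\mu\to\infty$ and $\vartheta\to0$, with $b$ and $\xi=\mu^2(1+b)/\lambda$ in compact subsets of $(0,\infty)$. Then
\[
\Gamma_+=-\frac{\pi\sqrt\xi\,J_1(2\sqrt\xi)}{2(1+b)}+o(1),\qquad\Gamma_-=o(1),
\]
where $J_1$ is the Bessel function. If $b$ stays in a compact subset of $(0,1)$, then $\Gamma_-\ne0$ for large $\mu$.
\end{lemma}

\begin{proof}
The limit profiles $\psi=s\zeta$ satisfy $\psi''=-N^2\psi/s^2$. Subtract from the integrand the derivative of
\[
N^{-2}\psi_1'(\zeta_3'\psi_b-\zeta_3\psi_b')-\zeta_3\psi_1\psi_b/s_1^2,
\]
a function which vanishes at $0$ and $\infty$. With $H_0=1/s_1+1/s_b$, the result is
\begin{gather}
\Gamma_\pm=(\lambda+b)\pf H_0\zeta_3'\zeta_1\zeta_b+\int(g_0\zeta_1+g_1\zeta_1')\zeta_b,\label{G2}\\
g_0=\zeta_3'\Big(\frac{\lambda+b}{s_3}+\frac{2s_b}{s_1}\Big)+\frac{s_b\zeta_3}{s_3^2}-\frac{s_b\zeta_3''}{N^2},\qquad g_1=\frac{(1+b)\zeta_3}{s_3}-\frac{s_1s_b\zeta_3''}{N^2}.\notag
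\end{gather}
Since $\lambda\approx\mu^2$, we have $|\zeta_3^{(m)}|\lesssim\mu^{-m}(1+y/\lambda)^{-m-1/2}$. The last integral in \eqref{G2} is therefore $O(\mu^{-1}\log\mu)$.

The Wronskian $W=\psi_1\psi_b'-\psi_b\psi_1'$ satisfies $W'=-N^2(1+b)H_0\zeta_1\zeta_b$ and $W(0)=0$. Hence
\[
\Gamma_\pm=\frac{\lambda+b}{N^2(1+b)}\int_{\pm s_b>0}W\zeta_3''+o(1).
\]
On $(0,b)$ we have $|W|\lesssim\mu|s_b|^{-1/2}$, so $\Gamma_-=o(1)$. On $(b,\infty)$,
\[
W=\mu\sin\big(\mu\log(s_1/s_b)-\vartheta\big)+O\big(\mu(s_1s_b)^{-1/2}\big),
\]
and the error contributes $O(\mu^{-1}\log\mu)$. In the main term put $y=\lambda z/\mu$. Integration by parts bounds the contribution of $z>z_0$ by $C(1/z_0+|\vartheta|)$. For $z<z_0$ we use dominated convergence. Thus
\[
(1+b)\Gamma_+=-\int_0^\infty\sin z\,\sin(\xi/z)\,dz+o(1).
\]
This classical sine transform equals $\frac\pi2\sqrt\xi J_1(2\sqrt\xi)$ \cite{Erdelyi}.

Now let $b<1$. In $C^\infty([0,b])$,
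\[
(\lambda+b)\Big(\zeta_3'-\frac\mu\lambda\Big)=\frac\mu\lambda\Big(-2y-\frac{N^2y^2}{2\lambda}+O(\mu^{-2})\Big),\qquad g_0=\frac\mu\lambda\Big(1+\frac{2s_b}{s_1}+O(\mu^{-2})\Big).
\]
Also $g_1=O(\mu^{-3})$ and $g_1(0)=O(\mu^{-5})$. The Wronskian identity gives $\pf_0^bH_0\zeta_1\zeta_b=0$, and $1+2s_b/s_1-2yH_0=-1-2bH_0$. We have
\[
\zeta_1\zeta_b=\frac{\cos\mu\chi_--\cos\mu\chi_+}{2\sqrt{(1+y)(b-y)}},\qquad\chi_\pm=-\log(1-y/b)\pm\log(1+y).
\]
Apply Lemma \ref{endpoint} to \eqref{G2}. The term with $y^2$, the term with $g_1$, and the remainders each contribute $O(\mu^{-4})$. With $u_\pm=b^{-1}\pm1$, we are left with
\[
\Gamma_-=-\frac\mu\lambda\int_0^b\zeta_1\zeta_b+O(\mu^{-4})=\frac{1}{2\mu\lambda\sqrt b}\Big(\frac1{2u_-}+\frac{u_-}{2u_+^2}-\frac{1+b^{-2}}{u_-^3}\Big)+O(\mu^{-4}).
\]
The bracket is negative, because $0<u_-<u_+$ and $u_-^2<1+b^{-2}$. Since $\mu\lambda\approx\mu^3$, it follows that $\Gamma_-\neq0$.
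\end{proof}

We can now verify (A2). Let $2\sqrt{\xi_0}=3.83\ldots$ be the first positive zero of $J_1$; the second is $7.01\ldots$. Put $\lambda_*=3\mu^2/(2\xi_0)$, and let $q=\tau/\lambda_*$ with $\tau\in[2.9,3.1]$. By \eqref{lambda} we can choose $M'$ so that $\lambda=\lambda_*(1+O(1/\mu))$. For the beat $j$ we then have
\[
b=\tau/j-1+o(1),\qquad\xi=\frac{2\tau}{3j}\xi_0+o(1).
\]
For $j=1$, $2\sqrt\xi\in[5,6]$, so $|\Gamma_+|>2|\Gamma_-|$ on the whole interval. For $j=2$, $b$ is close to $1/2$. So $\Gamma_-$ never vanishes, while $\Gamma_+$ has opposite signs at the two endpoints.

Fix any sufficiently large $R_*$. The last three properties pass to $I_\pm$ for all large $M$. Near a zero of $I_+$ for $j=2$, Lemma \ref{layer}(c) gives an open interval $\mathcal I$ of values of $q$ on which $\fa_1>0>\fa_2$. For each fixed rational $q\in\mathcal I$, conditions (A1) and (A2) persist for $R$ near $R_*$.

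\subsection{Non-resonance}

It remains to choose $M$ and $q\in\mathcal I$ so that (A3) and (A4) hold for almost every $R$. A countable covering by the neighbourhoods just found then proves Proposition \ref{exist}.

Take $M$ large with $\wp=2M-1$ prime. Take $q\in\mathcal I$ with denominator $\wp^e$ in lowest terms, where $e$ is large. All the frequencies are analytic in $R$ on a half-line. A resonance which fails as $R\to\infty$ therefore holds for at most countably many $R$.

Sturm comparison gives $|C_m(k)|\le N(k^2+m^2\pi^2)^{-1/2}\le|C_m(k)|+1$. Also $k_1^2\le4Q\mu T$ stays bounded as $R\to\infty$. Hence $k_1^2\to\pi^2\wp/3$ and $-\sigma_j/N\to\varpi_j\in(0,1)$, where
\[
\varpi_1^2=\frac{\wp}{\wp+3M^2},\qquad\varpi_2=2\varpi_1,\qquad\varpi_3^2=\frac{q^2\wp}{q^2\wp+3M_3^2}.
\]

\emph{Exact resonances.} Suppose that $n=(p,l)$, with $k(n)\ne0$, is a trapped wave of order $m$ for all $R$. Letting $R\to\infty$ shows that $(p\varpi_1+l\varpi_3)^2$ is rational. The number $\varpi_3^2/\varpi_1^2$ has odd $\wp$-adic valuation, so $\varpi_1\varpi_3$ is irrational. Hence $pl=0$.

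If $l=0$, the limit gives $(p^2-1)\wp=3(M-m)(M+m)$. This forces $m=M$ or $m=M-1$, so $n\in\PP$. If $p=0$, it gives $(l^2-1)q^2\wp=3(M_3^2-m^2)$. Then $\wp^{2e-1}$ divides $l^2-1$, which is at most $3M^2/q^2$. For large $e$ this forces $l=\pm1$, and again $n\in\PP$.

\emph{Non-degeneracy.} For $U\in\{0,1\}$ put $r_U=(c_3-U)/(c_1-U)$. As $R\to\infty$, both $r_U^2$ tend to $(\wp+3M^2)/(q^2\wp+3M_3^2)$, which lies between $1+1/M$ and $1+O(M'/M)$. At $R_*$ we have $r_0\ge2$, while $r_1-1$ is exponentially small in $M$. So neither function is constant. Since
\begin{equation}\label{wall}
\frac{\sigma(n)-Uk(n)}{\sigma_1-Uk_1}=p+lq\,r_U,
\end{equation}
the equality $\sigma(n)=Uk(n)$ with $n\ne0$ also holds for only countably many $R$. Thus, outside a countable set of $R$, $d(n)>0$ for every $n$ in (A3).

\emph{The Diophantine bound.} Let $\tau_m=|kC_m(k)|$. We need the estimates
\begin{equation}\label{tau}
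\tau_m\le\mu e^{-(m-1)\pi/\mu},\qquad0\le k\partial_k\tau_m\le\tau_m,\qquad0\le\partial_N\tau_m\le1 .
\end{equation}
For the first, note that consecutive zeros of an eigenfunction are at least $\pi/\mu$ apart in $\log s$, and all but the last lie in $|k|s<\mu$. For the second, $|C_m|$ decreases in $|k|$, while $\tau_m$ increases by domain monotonicity in the variable $|k|y$. For the third, let $\mathbb E$ denote the average with weight $\phi^2/s^2$. Then $\mathbb E(k^2s^2)\le E_m$, so $\partial\sqrt{E_m}/\partial|kc|=\sqrt{E_m}\,\mathbb E(1/|ks|)\ge1$.

Work on a compact interval of $R$ where $r_0'$ and $r_1'$ do not vanish. Suppose $d(n)<|n|^{-1-\eta}$. By \eqref{tau}, for some $U$ the number $|\sigma(n)-Uk(n)|$ is within $2|n|^{-1-\eta}$ of $0$ or of some $\tau_m(k(n))$ with $m\lesssim\log|n|$. For large $n$ this forces $|l|\approx|n|$. Then \eqref{wall} has $R$-derivative of size $|n|$, whereas the targets $\tau_m(k(n))/(\sigma_1-Uk_1)$ have bounded derivatives. The set of such $R$ has measure $O(|n|^{-2-\eta}\log|n|)$. This is summable over $\mathbb Z^2$, so the Borel--Cantelli lemma gives (A3) for almost every $R$.

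\emph{Separation.} As $|k|\to\infty$, $\tau_m$ increases to $z_m$, the $m$-th largest positive zero of the Macdonald function $K_{i\mu}$. The convergence is uniform in $m$ by \eqref{tau}. These zeros are simple, hence analytic in $R$. The Sturm bound shows that $z_m/N\to1$ as $R\to\infty$.

If (A4) fails, compactness gives $|\sigma_j-Uk_j|=|z-z'|$ for some $j$, some $U$, and some $z,z'\in\{0,z_1,z_2,\dots\}$. Divide by $N$ and let $R\to\infty$. The left side tends to $\varpi_j\in(0,1)$, and the right side to $0$ or $1$. So (A4) fails for only countably many $R$. This proves Proposition \ref{exist}. \qed

\section{Non-linear Computations}\label{nonlinear}

We now prove Theorem \ref{construct}. Quantities attached to the given admissible waves carry a superscript $0$ when they must be distinguished. Put $r=-2\fa_1/(3\fa_2)>0$.

We use six real parameters $(\alpha_1,\alpha_3,\vartheta,\beta_1,\beta_2,\beta_3)$, ranging over a compact ball on which $\alpha_1,\alpha_3>0$. All estimates are uniform on this ball. The amplitudes are
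\[
A_1=\nu^{1/2}\alpha_1,\qquad A_2=\nu^{1/2}\sqrt r\,\alpha_1e^{i\vartheta},\qquad A_3=\nu^{1/2}\alpha_3 .
\]
Keep the relations $(k_2,\sigma_2)=2(k_1,\sigma_1)$ and $k_3=qk_1$. Let $e_j$ and $\sigma_j^{\rm lin}$ be the trapped wave and its frequency at wavenumber $k_j$. By (A1), the equations
\[
\sigma_j^{\rm lin}-\sigma_j=\nu^{1/2}\beta_j,\qquad j=1,2,3,
\]
determine $(k_1,\sigma_1,\sigma_3)$ within $O(\nu^{1/2})$ of their original values. The leading term of our solution is
\[
w^{(1)}=\sum_jA_je_je^{i\varphi_j}+\text{c.c.}
\]

All unknowns are real functions of $(\varphi_1,\varphi_3,y)\in\T^2\times[0,1]$. Since $q$ is rational, they are periodic in $x$, with period $L=L_*+O(\nu^{1/2})$. They are time-periodic in the frame of speed $\sigma_1/k_1$. We write $\av{\cdot}$ for the average over $\T^2$. We sum norms over harmonics, $\|w\|_j=\sum_n\|w_n\|_j$, so that products are estimated harmonic by harmonic. For a function, $O(\nu^\gamma)$ without a norm refers to every $C^m$ norm.

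We first solve the equation with an additional force
\[
\mathfrak h=\sum_jh_j\theta_je^{i\varphi_j}+\text{c.c.}
\]
in the vorticity equation. We then choose the parameters so that $\mathfrak h=0$.

\subsection{Coordinates Following the Waves}

Transport by $w^{(1)}$ is too large to treat as a perturbation. We remove it in the spirit of the generalized Lagrangian mean \cite{AM}. Define
\[
\chi=\sum_j\frac{A_j\zeta_j}{ik_j}e^{i\varphi_j}+\text{c.c.},\qquad\zeta=\chi_x,\qquad\Omega=-N^2\sum_j\frac{A_j\zeta_j}{y-\sigma_j/k_j}e^{i\varphi_j}+\text{c.c.}
\]
Then $D_t\Omega=-N^2\zeta_x$ exactly. At each fixed $t$, let $\Phi_\tau$ be the flow of $\nabla^\perp\chi$, and put $\Phi=\Phi_1$. It preserves area and the walls. Set
\[
Z=y\circ\Phi-y=\zeta+O(\nu),\qquad\psi^\flat=\int_0^1\chi_t\circ\Phi_\tau\,d\tau+yZ+\tfrac12Z^2=\psi^{(1)}+O(\nu).
\]
Both vanish at the walls. Introduce new unknowns by
\[
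\omega\circ\Phi=\Omega+\tilde\omega,\qquad\theta\circ\Phi=\tilde\theta-NZ,\qquad\psi\circ\Phi=\psi^\flat+\tilde\psi .
\]
The integral in $\psi^\flat$ is the pullback of the Hamiltonian which generates $t\mapsto\Phi$. Since $\Phi$ preserves brackets, $D_t+\{\psi,\cdot\}$ becomes $D_t+\{\tilde\psi,\cdot\}$. The Laplacian becomes $\Delta_\Phi=\nabla\cdot\mathsf G\nabla$, where $\mathsf G=I+O(\nu^{1/2})$. Its Dirichlet inverse is given by a Neumann series, and
\[
\tilde\psi=\Delta_\Phi^{-1}\tilde\omega+\psi_0,\qquad\psi_0=\Delta_\Phi^{-1}\Omega-\psi^\flat=O(\nu).
\]
Note that $\theta_x=\{Ny+\theta,y\}$ and $(Ny+\theta)\circ\Phi=Ny+\tilde\theta$. Therefore
\begin{equation}\label{conj}
\big(\LL_\nu w+B(w,w)\big)\circ\Phi=\LL_\nu\tilde w-\NN(\tilde w),
\end{equation}
where $\tilde w=(\tilde\omega,\tilde\theta)$ and
\begin{align*}
\NN_1&=-N^2(Z-\zeta)_x-\{\tilde\psi,\Omega+\tilde\omega\}+N\{\tilde\theta,Z\}+\nu\Delta_\Phi\Omega+\nu(\Delta_\Phi-\Delta)\tilde\omega,\\
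\NN_2&=-N(\tilde\psi-\Delta^{-1}\tilde\omega)_x-\{\tilde\psi,\tilde\theta\}-\kappa N\Delta_\Phi Z+\kappa(\Delta_\Phi-\Delta)\tilde\theta .
\end{align*}
We will solve $\LL_\nu\tilde w=\NN(\tilde w)+(\mathfrak h,0)$. Decompose
\[
\NN(\tilde w)=\NN(0)+\mathcal A\tilde w+\mathcal B\tilde w+\mathcal Q(\tilde w,\tilde w),\qquad\mathcal Q(w,w')=-\{\Delta_\Phi^{-1}\omega,w'\}.
\]
Here $\mathcal A$ collects the inviscid linear terms of first order in the $A_j$, and $\mathcal B$ collects the other linear terms. The operator $\mathcal A$ shifts harmonics only by elements of $\PP$. Writing the brackets in $\NN_1$ in divergence form, we get
\begin{equation}\label{ABQ}
\begin{gathered}
\|\mathcal Aw\|_0\lesssim\nu^{1/2}\|w\|_0,\qquad\|\mathcal Bw\|_0\lesssim\nu\|w\|_1+\nu^{3/2}\|w\|_2,\\
\|\mathcal Q(w,w')\|_0\lesssim\|w\|_0^{1/2}\|w\|_1^{1/2}\|w'\|_1 .
\end{gathered}
\end{equation}

\subsection{The Approximate Solution}

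The forcing $-\LL_0w^{(1)}-B(w^{(1)},w^{(1)})$ is $O(\nu)$, vanishes at the walls, and has finitely many harmonics. Its mean is zero because the $e_j$ are real. We define a response $w^{(2)}$ harmonic by harmonic.
\begin{itemize}
\item On $\PP$, use Lemma \ref{border} with $\nu=0$. This produces a force $\mathfrak h^{(2)}=O(\nu)$.
\item On the beats, use $A_j\bar A_3$ times the function $w^\nu$ of Lemma \ref{layer}, and its conjugate. Call this part $w_b$.
\item The remaining harmonics have negative speed and are non-resonant by (A3). On them, invert $\LL_0$.
\end{itemize}
By \eqref{res}, the inviscid responses are smooth and vanish at the walls.

Let $w^\flat=(\Omega,-NZ)\circ\Phi^{-1}=w^{(1)}+O(\nu)$, which corresponds to $\tilde w=0$. Set $W=w^{(2)}-(w^\flat-w^{(1)})$. Then
\begin{equation}\label{W}
W=w_b+O(\nu),\qquad\|W\|_0\lesssim\nu\ell^{1/2},\qquad\|W\|_1\lesssim\nu^{2/3},\qquad\|W\|_2\lesssim\nu^{1/3}.
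\end{equation}
Evaluating \eqref{conj} at $\tilde w=0$ shows that $\LL_\nu W=\NN(0)+(\mathfrak h^{(2)},0)+O(\nu^{3/2})$. By \eqref{ABQ}, the residual $\mathcal E=\NN(W)+(\mathfrak h^{(2)},0)-\LL_\nu W$ satisfies
\begin{equation}\label{E}
\sum_n(1+|n|)\|\mathcal E_n\|_0\lesssim\nu^{3/2}\ell .
\end{equation}
The weight is allowed because $w_b$ has four harmonics and all other factors are smooth.

\subsection{Nonzero Harmonics}

As in \cite{CW}, we isolate the sites where the inverse is largest. Let
\[
\Sg=\{n:\ \nu^{-1/4+\eta}\le|k^0(n)|\le\nu^{-1/3},\ d^0(n)\le d_0\},\qquad\mathcal R=\mathbb Z^2\setminus(\Sg\cup\{0\}).
\]
These sets do not depend on the six parameters. By (A4), $\Sg+\PP\subset\mathcal R$ for small $\nu$. We claim that the inverse has the following bounds from $\|\cdot\|_0$ to $(\|\cdot\|_0,\|\cdot\|_1,\|\cdot\|_2)$, up to a factor $C\nu^{-3\eta}$:
\begin{equation}\label{sites}
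(\nu^{-1/3},\nu^{-2/3},\nu^{-7/6})\ \text{ on }\mathcal R,\qquad(\nu^{-1/2},\nu^{-3/4},\nu^{-5/4})\ \text{ on }\Sg .
\end{equation}

On $\PP$ the inverse is understood as in Lemma \ref{border}, which gives the bound. If $k(n)=0$ and $n\neq0$, then $|\sigma(n)|\gtrsim1$ and the operator is diagonal in the sine basis. In all other cases we use Proposition \ref{resolvent}. On $\Sg$, and when $|k^0(n)|\ge\nu^{-1/3}$, use the second entries of its minima.

For the remaining $n$, either $d(n)\gtrsim1$ or $|n|\lesssim|k(n)|$. Also $|d(n)-d^0(n)|\lesssim\nu^{1/2}|n|$ by \eqref{tau}. If $|k^0(n)|<\nu^{-1/4+\eta}$, condition (A3) therefore gives $d(n)\gtrsim\nu^{1/4}$. Otherwise $d(n)\gtrsim1$ by the definition of $\Sg$. In both cases the first entries of the minima give \eqref{sites}.

We seek $\tilde w=W+v$ in the ball $\tn v\le\nu^{-1/20}$, where
\[
\tn v=\nu^{-25/24}\|v\|_0+\nu^{-5/6}\|v\|_1+\nu^{-1/3}\|v\|_2+\nu^{-7/6}\|\Pi_{\mathcal R}v\|_0
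\]
and $\Pi$ denotes restriction to a set of harmonics. In this ball,
\begin{equation}\label{v}
\|v\|_0\le\nu^{119/120},\qquad\|v\|_1\le\nu^{47/60},\qquad\|v\|_2\le\nu^{17/60}.
\end{equation}
For $f$ of mean zero, \eqref{sites} gives
\begin{equation}\label{inv}
\tn{\LL_\nu^{-1}f}\lesssim\nu^{-3\eta}\big(\nu^{-3/2}\|f\|_0+\nu^{-19/12}\|\Pi_{\Sg}f\|_0\big).
\end{equation}

Define the nonzero harmonics of a map $\mathcal G$ by applying $\LL_\nu^{-1}$ to those of $\mathcal E+\NN(W+v)-\NN(W)$. At $v=0$ they have norm $O(\nu^{-4\eta})$, by \eqref{E} and \eqref{inv}. For $v$ in the ball and $\tn{v'}\le1$, estimates \eqref{ABQ}, \eqref{W} and \eqref{v} give
\begin{gather*}
\|\mathcal Av'\|_0\lesssim\nu^{37/24},\qquad\|\Pi_{\Sg}\mathcal Av'\|_0\lesssim\nu^{1/2}\|\Pi_{\mathcal R}v'\|_0\le\nu^{5/3},\qquad\|\mathcal Bv'\|_0\lesssim\nu^{11/6},\\
\|\mathcal Q(v',\tilde w)\|_0+\|\mathcal Q(\tilde w,v')\|_0\lesssim\nu^{15/16+2/3}+\nu^{199/240+5/6}\lesssim\nu^{77/48}.
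\end{gather*}
By \eqref{inv}, this part of $\mathcal G$ has Lipschitz constant $O(\nu^{1/48-3\eta})$.

\subsection{The Mean Flow}

On the mean the inverse costs $\nu^{-1}$, and we need a cancellation. We use $\av{\{f,g\}}=\partial_y\av{f_xg}$. The inviscid terms of first order in $\av{\NN_1}$ are the $y$-derivative of
\[
\av{N\tilde\theta_x\zeta-\tilde\psi_x\Omega}=-N^{-1}\av{\Omega(D_t\tilde\theta+N\tilde\psi_x)}=N^{-1}\av{\Omega(\{\tilde\psi,\tilde\theta\}-\kappa\Delta_\Phi(\tilde\theta-NZ))}.
\]
Here we used $D_t\Omega=-N^2\zeta_x$, and then the $\tilde\theta$ equation, which contains no added force. Given that equation, the mean equations are equivalent to
\begin{equation}\label{mean}
\begin{split}
-\kappa\av{\tilde\theta}''&=-\av{\tilde\psi_x\tilde\theta}'+\kappa\av{(\Delta_\Phi-\Delta)\tilde\theta-N\Delta_\Phi Z},\\
-\nu\av{\tilde\omega}''&=-\av{\tilde\psi_x\tilde\psi_y}''+J'+\nu\av{(\Delta_\Phi-\Delta)\tilde\omega+\Delta_\Phi\Omega}-\kappa N^{-1}\av{\Omega\Delta_\Phi(\tilde\theta-NZ)}',
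\end{split}
\end{equation}
where
\[
J=\av{\tilde\psi_x(\Delta\tilde\psi-\tilde\omega)-N\tilde\theta(Z-\zeta)_x+N^{-1}\Omega\{\tilde\psi,\tilde\theta\}}.
\]
Define $\av{\mathcal G(v)}$ by solving these Dirichlet problems, with right sides evaluated at $W+v$, and subtracting $\av W=O(\nu)$. There are three kinds of terms.

\emph{Viscous terms.} Those independent of $\tilde w$ are $O(\nu^2)$, and their response is $O(\nu)$. Those linear in $\tilde w$ have response at most $C\nu^{1/2}\|\tilde w\|_j$ in $\|\cdot\|_j$, for $j=1,2$. For $j=1$ this follows by integrating by parts in the divergence form of $\Delta_\Phi$. So in $\tn\cdot$ their size and Lipschitz constant are $O(\nu^{1/8})$.

\emph{Quadratic fluxes.} The fluxes $\av{\tilde\psi_x\tilde\theta}$ and $\av{\tilde\psi_x\tilde\psi_y}$ involve only the nonzero harmonics of $(\nabla\tilde\psi,\tilde\theta)$. Note that $\|\Pi_{\Sg}v\|_0\lesssim\nu^{1/4-\eta}\|v\|_1$. Hence these harmonics have size $(\nu^{1-\eta},\nu^{2/3})$ in $(L^2,H^1)$, and Lipschitz constants $(\nu^{13/12-\eta},\nu^{5/6})$ with respect to $\tn v$. In $(L^1,L^2,H^1)$ the fluxes therefore have
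\[
\text{size }(\nu^{2-2\eta},\nu^{11/6-2\eta},\nu^{3/2-\eta}),\qquad\text{Lipschitz constants }(\nu^{25/12-2\eta},\nu^{23/12-2\eta},\nu^{13/8-\eta}).
\]
The response in $(\|\cdot\|_0,\|\cdot\|_1,\|\cdot\|_2)$ is bounded by $C\nu^{-1}$ times these quantities.

\emph{The flux $J$.} In $L^2$, the function $\Delta\tilde\psi-\tilde\omega$ has size $O(\nu)$ and Lipschitz constant $O(\nu^{4/3})$. It follows that $J$ obeys the same $L^1$ and $L^2$ bounds as the quadratic fluxes. Its response is at most $C\nu^{-1}\|J\|_{L^1}$ in $\|\cdot\|_1$, and at most $C\nu^{-1}\|J\|_{L^2}$ in $\|\cdot\|_2$.

Altogether, $\av{\mathcal G}$ has size $O(\nu^{-1/24-2\eta})$ and Lipschitz constant $O(\nu^{1/24-2\eta})$ in $\tn\cdot$. Since $1/24+2\eta<1/20$, the map $\mathcal G$ is a contraction of the ball for small $\nu$. Its fixed point gives a solution of
\begin{equation}\label{forced}
\LL_\nu w+B(w,w)=(\mathfrak h\circ\Phi^{-1},0),\qquad|h_j|\lesssim\nu .
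\end{equation}
For fixed $\nu$ and $v$, $\mathcal G(v)$ is continuous in the six parameters, by dominated convergence in $n$. Hence so are the fixed point and the $h_j$.

From now on $\|\cdot\|_j$ denotes the supremum in $t$ of the corresponding Sobolev norm on $\T_L\times[0,1]$. It is controlled by the summed norm, and composition with $\Phi^{\pm1}$ is bounded in it. Also $\|W\circ\Phi^{-1}-W\|_j\lesssim\nu^{1/2}\|W\|_{j+1}$ for $j=0,1$. Thus
\begin{equation}\label{dec}
w=w^{(1)}+w_b+w_r,\qquad\|w_r\|_0\lesssim\nu^{119/120},\quad\|w_r\|_1\lesssim\nu^{47/60},\quad\|w_r\|_2\lesssim\nu^{17/60}.
\end{equation}

\subsection{The Amplitude Equations}

Pair \eqref{forced} with $e_je^{i\varphi_j}$ in the form $[\cdot,\cdot]$, and average over the phases. Let $w'=w-w^{(1)}$. Because $\LL_0$ is skew, the terms containing $w'$ are $O(\nu^{1/2}\|w'\|_0+\|w'\|_0\|w'\|_1)=o(\nu)$. The resonant quadratic terms are given by \eqref{FG} with equal speeds. Put $\gamma_0=3k_1N^3\int\zeta_1^2\zeta_2/s_1$, which is nonzero by (A1). We obtain
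\begin{equation}\label{h}
\begin{split}
h_1\|\theta_1\|^2&=i\big(\nu^{1/2}\beta_1\fp_1A_1-\gamma_0A_2\bar A_1\big)+o(\nu),\\
h_2\|\theta_2\|^2&=i\big(\nu^{1/2}\beta_2\fp_2A_2-\gamma_0A_1^2\big)+o(\nu),\\
h_3\|\theta_3\|^2&=i\nu^{1/2}\beta_3\fp_3A_3+o(\nu).
\end{split}
\end{equation}

The amplitudes are determined at the next order. We find them from two exact invariants of the inviscid system, the pseudomomentum and the pseudoenergy (see \cite{Shepherd}):
\[
\int\omega\theta,\qquad\int\Big(y\theta+\frac{\theta^2}{2N}\Big)\omega-\frac N2\int\big(|\nabla\psi|^2+\theta^2\big).
\]
The first is conserved because $\int\theta\theta_x=\int\psi_x\omega=0$. In the second, each of the two terms has time derivative $N\int\psi_x\psi_y$. Its variational derivatives are
\[
g_\omega=y\theta+N\psi+\frac{\theta^2}{2N},\qquad g_\theta=y\omega-N\theta+\frac{\omega\theta}N,
\]
and they vanish at the walls. Test \eqref{forced} with $(\theta,\omega)$ and with $(g_\omega,g_\theta)$. This is legitimate since $\|w\|_2<\infty$. It gives
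\begin{equation}\label{bal}
\begin{split}
\D_0&:=(\nu+\kappa)\int\av{\nabla\omega\cdot\nabla\theta}\,dy=\int\av{(\mathfrak h\circ\Phi^{-1})\theta}\,dy,\\
\D_1&:=\int\av{\nu\nabla\omega\cdot\nabla g_\omega+\kappa\nabla\theta\cdot\nabla g_\theta}\,dy=\int\av{(\mathfrak h\circ\Phi^{-1})g_\omega}\,dy .
\end{split}
\end{equation}

We evaluate $\D_0$ and $\D_1$ using \eqref{dec}. Interpolating between $\|\cdot\|_1$ and $\|\cdot\|_2$ in each harmonic, separately for $W$ and $v$, gives
\begin{equation}\label{Lip}
\|(u,\theta)\|_{W^{1,\infty}}+\|(u,\theta)\|_{H^{3/2}}\lesssim\nu^{1/2}.
\end{equation}
So the cubic terms in $\D_1$ are $O(\nu^2\|w\|_2)=o(\nu^2)$.

After an integration by parts, the quadratic terms are bilinear forms bounded by $C\nu\|w\|_1\|w'\|_2$, with the arguments in either order. The terms containing $w_r$ are thus $O(\nu^{1+47/60+17/60})=o(\nu^2)$. There are no cross terms between $w^{(1)}$ and $w_b$, since their harmonics differ.

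For a trapped wave, the linear part of $(g_\omega,g_\theta)$ is $c_j(\theta_j,\omega_j)$. For $w_b$, the leading part of $\D_1$ is the integrand of $\D_0$ multiplied by $y$, and the rest is $o(\nu^2)$. Put $n_1=\alpha_1^2$, $n_2=r\alpha_1^2$ and $n_3=\alpha_3^2$. By \eqref{pd} and Lemma \ref{layer}(b), with all coefficients evaluated at the admissible waves,
\begin{equation}\label{lim}
\begin{split}
\frac{(\D_0,\D_1)}{2\nu^2}&\to\sum_{j=1}^3\fd_jn_j(1,c_j)+\sum_{j=1}^2\fa_jn_jn_3\,(k_j-k_3,\sigma_j-\sigma_3)\\
&=n_1\Big(\frac{\fd_1+r\fd_2}{k_1}-\frac{\fa_1n_3}3\Big)(k_1,\sigma_1)+n_3\Big(\frac{\fd_3}{k_3}-\frac{\fa_1n_1}3\Big)(k_3,\sigma_3).
\end{split}
\end{equation}
In the last line we used $\fa_1+r\fa_2=\fa_1/3$ and $\fa_1+2r\fa_2=-\fa_1/3$.

Now impose the six real equations
\begin{equation}\label{six}
\nu^{-1}h_1=0,\qquad\nu^{-1}\im(h_2e^{-i\vartheta})=\nu^{-1}\im h_3=0,\qquad\nu^{-2}\D_0=\nu^{-2}\D_1=0 .
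\end{equation}
By \eqref{h} and \eqref{lim}, their left sides converge uniformly as $\nu\to0$. The limit system has the zero
\[
\alpha_1^2=\frac{3\fd_3}{k_3\fa_1},\quad\alpha_3^2=\frac{3(\fd_1+r\fd_2)}{k_1\fa_1},\quad\vartheta=0,\quad\beta_1=\frac{\gamma_0\sqrt r\alpha_1}{\fp_1},\quad\beta_2=\frac{\gamma_0\alpha_1}{\sqrt r\,\fp_2},\quad\beta_3=0 .
\]
This zero is nondegenerate. Indeed, \eqref{lim} determines $\alpha_1$ and $\alpha_3$ because $c_1\ne c_3$. Next, $\re h_1=0$ determines $\vartheta$ because $\gamma_0\ne0$. The other three equations then determine the $\beta_j$. We centre the parameter ball at this zero. By Brouwer degree, \eqref{six} has a solution for every small $\nu$.

At such a solution $h_1=0$, and $h_2\bar A_2$ and $h_3\bar A_3$ are real. By \eqref{dec}, the identities \eqref{bal} become
\[
\sum_{j=2,3}h_j\bar A_j\|\theta_j\|^2(1,c_j)=o(\nu^{1/2})\,(|h_2|+|h_3|).
\]
Since $c_2\neq c_3$ and $|A_j|\approx\nu^{1/2}$, this forces $h_2=h_3=0$. Hence $w$ solves \eqref{eq} for all $t\in\R$, and it is smooth by parabolic regularity. The upper bound in Theorem \ref{main} is \eqref{Lip}. The lower bound follows from \eqref{dec}. This proves Theorem \ref{construct}. \qed

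\section{Appendix}

We first prove Lemma \ref{layer}. The connection rule at the critical level is due to Booker and Bretherton \cite{BB}, and its relation to the viscous problem was studied by Hazel \cite{Hazel}.

\begin{proof}[Proof of Lemma \ref{layer}]
\emph{The inviscid solution.} The equation $s^2\TT\psi=sF+NG$ has a real analytic solution $\psi_*$, because its indicial roots $1/2\pm i\mu$ are not integers. Let $\psi^\pm=(s-i0)^{1/2\pm i\mu}(1+O(s^2))$ be the Frobenius solutions of the homogeneous equation. Put
\[
\psi^0=\psi_*+e^{-\pi\mu}a_1\psi^++a_2\psi^-,\qquad\omega^0=\Delta\psi^0,\qquad\theta^0=(s\omega^0-F)/N .
\]
Then $\LL_0w^0=f$ in distributions. By Green's formula on each side of $c$, the wall conditions on $\psi^0$ are equivalent to
\begin{equation}\label{conn}
I_+=\mu\big(e^{-\pi\mu}e^{-i\vartheta_+}a_1+e^{i\vartheta_+}a_2\big),\qquad I_-=-i\mu\big(e^{-i\vartheta_-}a_1+e^{-\pi\mu}e^{i\vartheta_-}a_2\big).
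\end{equation}
This system is uniquely solvable. By \eqref{res}, $\omega^0$ and $\theta^0$ also vanish at the walls. Define $\fa=k^{-1}\re[f,w^0]$.

To compute $\fa$, we may assume that $f$ and $\psi_*$ vanish near $c$. Indeed, subtracting a smooth compactly supported function from $w^0$ does not change $\re[\LL_0w^0,w^0]$, since $\LL_0$ is skew. Away from $c$, \eqref{res} gives $\im(F\bar\theta^0+G\bar\omega^0)=-N\mathcal J'$, where $\mathcal J=\im(\bar\psi^0\partial_y\psi^0)$. Therefore
\[
\fa=N\big(\mathcal J(c-)-\mathcal J(c+)\big)=N\mu(1+e^{-2\pi\mu})\big(|a_2|^2-|a_1|^2\big).
\]
If $|a_2|\le|a_1|$, then \eqref{conn} gives $|I_+|\le\frac43\mu|a_1|\le2|I_-|$. The symmetric statement holds if $|a_1|\le|a_2|$. This proves (c).

\emph{The viscous correction.} Multiply $\psi^0$ and $\theta^0$ by a cutoff $\chi_0\in C_c^\infty(0,1)$ equal to one near $c$. The result solves the inviscid problem on the whole line with a forcing in $C_c^\infty$. Expand it in the functions $e^{-izs}$, $z\in\R$. Let $p=k^2+z^2$, and use the symmetrized variables $V=(p^{-1/4}\hat\omega,p^{1/4}\hat\theta)$ of \cite{BCD}. The viscous system with the same forcing is
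\[
V'=\big(\mathsf A-\varepsilon p\operatorname{diag}(1,P)\big)V+g,\qquad\mathsf A=\begin{pmatrix}-p'/4p&iNp^{-1/2}\\iNp^{-1/2}&p'/4p\end{pmatrix},
\]
where $g$ is a Schwartz function. The inviscid solution $V^0$ decays rapidly as $z\to-\infty$, because $(s-i0)^a$ has spectrum in $z\ge0$. We have $\mathsf A=\mathsf A_\infty/z+O(z^{-3})$, where $\mathsf A_\infty$ has eigenvalues $\pm i\mu$. So the inviscid propagator is bounded on $z\ge0$.

Multiply the viscous term by a smooth cutoff which vanishes for $z\le0$ and equals one for $z\ge1$. Let $V^\nu$ be the solution which agrees with $V^0$ for $z\le0$. It solves the viscous system up to a Schwartz error of size $O(\varepsilon)$. Gr\"onwall's inequality applies for $z\le C\varepsilon^{-1/3}$, and the damping dominates $\mathsf A$ for larger $z$. Differentiating the equation then gives, for $z\ge0$ and all $j,m$,
\[
|\partial_z^jV^\nu|\lesssim(1+z)^{-j}(1+\varepsilon z^3)^{-m},\qquad|\partial_z^j(V^\nu-V^0)|\lesssim\varepsilon(1+z)^{3-j}.
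\]
Hence the corresponding changes in $\psi$ and $\theta$ are $O(\varepsilon)$, both as distributions and in $C^\infty$ away from $c$. Multiply these changes by $\chi_0$ and add them to $(\psi^0,\theta^0)$. This defines $w^\nu$, and $\LL_\nu w^\nu=f+O(\nu)$. The bounds in (a) follow from $\|w^\nu\|_j^2\lesssim1+\int p^{j-1/2}|V^\nu|^2dz$.

The measures in (b) are bounded by (a), and they tend to zero away from $c$. Their total mass is $\re[\LL_\nu w^\nu,w^\nu]$, which tends to $\re[f,w^0]=k\fa$. This proves (b).
\end{proof}

\begin{lemma}\label{endpoint}
Let $b$ lie in a compact subset of $(0,1)$. Let $\chi=-\log(1-y/b)\pm\log(1+y)$, and let $g=(b-y)^{-3/2}\tilde g$ with $\tilde g\in C^\infty([0,b])$. Then, for $\mu\ge1$,
\[
\pf_0^bge^{i\mu\chi}dy=\frac i\mu\,\frac g{\chi'}(0)-\frac1{\mu^2}\,\frac1{\chi'}\Big(\frac g{\chi'}\Big)'(0)+O\big(\mu^{-3}\|\tilde g\|_{C^4}\big).
\]
\end{lemma}

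\begin{proof}
The function $1/\chi'$ is $b-y$ times a smooth positive function. So $g\mapsto(g/\chi')'$ preserves the stated class, with the loss of one derivative. Integrate by parts three times. After the substitution $z=e^{-\chi}$, the remaining integral has the form $\pf_0^1z^{-3/2-i\mu}h(z)\,dz$. Subtracting $h(0)$ from $h$ shows that it is $O(\|h\|_{C^1})$, uniformly in $\mu$.
\end{proof}

\end{document}
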